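\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fL}{\mathfrak L}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fN}{\mathfrak N}
\newcommand{\cF}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cX}{\mathcal X}
\newcommand{\bb}{\boldsymbol b}

\begin{document}

\title{Correlated Surfaces:\\ Thermalization and Scattering for\\ Infinitely Extended Interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study fermions that interact along an entire surface, so that the total interaction energy is infinite. The main example is a two-dimensional Hubbard layer on top of a three-dimensional metal. We prove that, at small but fixed coupling, the M\o ller maps exist and are automorphisms of the CAR algebra. The system therefore has exactly one equilibrium state at every temperature, zero included. If the metal is initially thermal, this state is reached from an {\it arbitrary} initial state of the layer. Two metals in contact along a plane reach a stationary state, and we compute its heat flux per unit area to leading order.

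The proof bounds the Dyson series by a sum over trees. The sums over positions, which diverge, are avoided with the help of Bernstein's inequality. Only the operator norm of the one-particle propagator on the surface has to be integrable in time.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Description of the problem}

Consider a two-dimensional layer of interacting electrons that exchanges particles with a metal underneath. If the interaction is weak, one expects the layer to forget its initial state and to adopt the temperature and the chemical potential of the metal. One also expects the metal to suppress the magnetic or superconducting order that an isolated layer may develop at low temperature. We derive both statements from the Hamiltonian dynamics, for a layer of infinite area, at fixed coupling, and down to zero temperature.

When the interaction is confined to a bounded region, questions of this kind are answered by algebraic scattering theory [He, Rob, Ru]. A weak local perturbation of the free Fermi dynamics is conjugate to the free dynamics [BM]; see also [Ev]. Fr\"ohlich, Merkli and Ueltschi [FMU] used this to construct stationary states of junctions. They expand the multiple commutators of the Dyson series into trees, attach to each edge a propagator that is integrable in time, and count the trees. The result is a geometric bound that is uniform in time and does not refer to any state. This is the idea on which we build. Refinements of the estimate are given in [MB], and applications to linear response and to Green--Keldysh functions in [JOP, CMP].

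In all these works the {\it total} interaction is a small bounded operator. The admissible coupling tends to zero as the interacting region grows, and an infinite surface is excluded; compare the discussion in [LS], Sect.~2. Keeping track of the positions of the vertices does not help. On the boundary of a cubic half-lattice, the propagator is the product of a planar propagator, whose $\ell^1$ norm grows like $t$, and of a factor of size $t^{-3/2}$ that describes escape into the bulk. Each edge of a tree thus contributes $\int^\infty t^{-1/2}dt$, which diverges. In equilibrium, cluster expansions do treat extended interactions [Sa], but with a threshold that depends on the temperature.

For a single particle the remedy is well known. Only the {\it operator norm} of the propagator between interacting sites matters [Ka], and here it decays like $t^{-3/2}$; see [JL] for potentials supported on a surface. We prove that integrability of this norm suffices for infinitely many fermions as well, at arbitrary density. To our knowledge, this is the first proof of asymptotic completeness at positive density, and of convergence to a stationary state at fixed coupling, for fermions interacting along an infinite surface of a metal. Estimates for weakly interacting fermions without sums over positions have recently been obtained in [FFF, ZMT]. They hold in the normalized Frobenius norm, which corresponds to infinite temperature, and for times at most of the order of the inverse coupling.

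Two ingredients are added to the tree bound. The first is a commutator estimate due, for quantum spins, to Kuwahara [Ku]. The commutator of an extensive local Hamiltonian with an operator of degree $n$ is at most a constant times $n$ times the norm of that operator, whatever the volume. We prove a fermionic version that counts the degree only in a prescribed subspace. The second ingredient provides the subspaces. We represent the free fields in an auxiliary algebra that splits into orthogonal {\it time slots}, each of which contains the whole surface. The trees then record which vertices share a slot, and positions never appear.

\subsection{Contents of the paper}

Section 2 introduces extended interactions and the two assumptions, (A1) and (A2), under which we work. It also explains what the existence of scattering automorphisms implies for equilibrium and stationary states.

Section 3 describes surfaces and planar junctions of lattice metals, verifies the assumptions, and derives the physical results, Theorem \ref{thm:main}. An example shows that the coupling does have to be small.

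Section 4 contains the bound on the Dyson series, Theorem \ref{thm:tree}, and the construction of the M\o ller automorphisms, Corollary \ref{cor:moller}. It does not depend on Section 3.

In Section 5 we compute the heat flux through a planar thermal contact and show that the entropy production per unit area is strictly positive.

We close the introduction by stating the results in the simplest case. Let electrons hop on $\Z^2\times\{1,2,\dots\}$, with amplitude $\eta\in(0,1]$ between the top layer and the second one, and with amplitude $1$ across all other bonds. Let them interact in the top layer through
\[
W=U\sum_{x\in\Z^2}n_{x\uparrow}n_{x\downarrow}.
\]
{\it There is a constant $U_0(\eta)>0$ such that the following statements hold for $|U|<U_0(\eta)$.}
\begin{itemize}
\item[-] {\it The M\o ller maps exist in norm and are automorphisms. They conjugate the interacting dynamics to the free one.}
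\item[-] {\it For each chemical potential there is exactly one KMS state at each positive temperature, and exactly one ground state.}
\item[-] {\it Every state whose restriction to the substrate is a thermal state of the substrate converges, as $t\to\infty$, to the equilibrium state with the same temperature and chemical potential.}
\end{itemize}
The last statement covers global quenches: the layer may start, for instance, in a N\'eel state. The substrate is non-interacting throughout, and we make no claim about interactions that fill the bulk.

\section{Elements of a general theory of extended interactions}

\subsection{Free dynamics and interactions}

Let $\fh$ be a separable Hilbert space and $\cF$ the CAR algebra over $\fh$. A selfadjoint operator $h$ on $\fh$ defines the free dynamics, and the identity defines the gauge transformations:
\[
\alpha^0_t(a^*(f))=a^*(e^{ith}f),\qquad \varphi_s(a^*(f))=a^*(e^{is}f).
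\]
The operators $\gamma(f)=a(f)+a^*(f)$ are selfadjoint and real-linear in $f$. They generate $\cF$ and satisfy
\begin{equation}\label{car}
\{\gamma(f),\gamma(f')\}=2f\cdot f',\qquad f\cdot f':={\rm Re}\,\langle f,f'\rangle .
\end{equation}

The interacting orbitals form an orthonormal basis $(\delta_y)$ of a closed subspace $\fs\subset\fh$, which may have infinite dimension. Let $J:\fs\to\fh$ be the inclusion. We enumerate the vectors $\delta_y$ and $i\delta_y$ as $(e_x)_{x\in\cX}$, where $\cX$ is a countable ordered set. For $X=\{x_1<\dots<x_q\}\subset\cX$ with $q$ even, put
\[
\gamma_X=i^{q/2}\gamma(e_{x_1})\cdots\gamma(e_{x_q}).
\]
This is a selfadjoint unitary. An interaction is a formal sum $W=\sum_Xw_X\gamma_X$ with real coefficients.

\medskip
{\bf (A1) Finite strength per orbital.} {\it There is an even number $p$ such that $w_X=0$ unless $|X|\in\{2,4,\dots,p\}$, and}
\begin{equation}\label{norm}
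\|w\|:=\sup_{x\in\cX}\sum_{X\ni x}|w_X|<\infty .
\end{equation}

Translation invariance is not required. The Hubbard interaction has $p=4$ and $\|w\|=|U|/2$, once a constant is dropped.

For finite $\Lambda\subset\cX$, the operator $W_\Lambda=\sum_{X\subset\Lambda}w_X\gamma_X$ is bounded. Let $\alpha^\Lambda_t$ be the perturbation of $\alpha^0_t$ by $W_\Lambda$. We call $W$ gauge invariant if $W_\Lambda$ is gauge invariant along some sequence $\Lambda\nearrow\cX$.

The second assumption says that particles leave $\fs$.

\medskip
{\bf (A2) Dispersion in operator norm.} {\it The subspace $\fs$ lies in the domain of $h$. There are a bounded selfadjoint operator $h_\fs$ on $\fs$ and a number $\theta\in[0,1]$ such that, with $\tilde J=J+i(hJ-Jh_\fs)$,}
\begin{equation}\label{kappa}
\kappa:=\int_\R(1+|t|)^\theta\,k(t)\,dt<\infty,\qquad k(t):=\|\tilde J^*e^{ith}\tilde J\| .
\end{equation}

The operator $\tilde J$ is bounded, by the closed graph theorem. One may always try $h_\fs=0$; a better choice removes the motion along the surface. The exponent $\theta$ only serves to give a rate of convergence. Our smallness condition will be $\|w\|<w_0$, where
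\begin{equation}\label{w0}
w_0:=\big(e\,p^{4+p/2}M^p\big)^{-1},\qquad M:=90(1+\kappa).
\end{equation}
We have not tried to optimize these constants.

\subsection{Equilibrium states and stationary states}

In Section 4 we deduce the following property from (A1), (A2) and $\|w\|<w_0$.

\medskip
{\bf (A3) Existence of scattering automorphisms.} {\it For all $a\in\cF$ the limits
\[
\alpha_t(a)=\lim_{\Lambda\nearrow\cX}\alpha^\Lambda_t(a),\qquad
\sigma_\pm(a)=\lim_{t\to\pm\infty}\alpha^0_{-t}\alpha_t(a)
\]
exist in norm. The maps $\alpha_t$ form a strongly continuous group of $*$-automorphisms, and $\sigma_\pm$ are $*$-automorphisms of $\cF$.}
\medskip

For $0\le\varrho\le1$, let $\omega_\varrho$ be the gauge invariant quasi-free state with $\omega_\varrho(a^*(f)a(f'))=\langle f',\varrho f\rangle$. Let $F_{\beta,\mu}(E)=(1+e^{\beta(E-\mu)})^{-1}$, and let $F_{\infty,\mu}$ be the indicator function of $(-\infty,\mu)$. By an {\it equilibrium state} with parameters $\beta\in(0,\infty]$ and $\mu\in\R$ we mean a $\beta$-KMS state of the group $\alpha_t\varphi_{-\mu t}$, or a ground state of this group if $\beta=\infty$.

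We use the following standard fact ([BR], Examples 5.3.2 and 5.3.20). If $h$ has no eigenvalues, then for all $\beta\in(0,\infty]$ and $\mu\in\R$ the free dynamics has exactly one equilibrium state, namely $\omega_{F_{\beta,\mu}(h)}$.

\begin{proposition}\label{prop:states}
Assume (A3).
\begin{itemize}
\item[(i)] If $W$ is gauge invariant and $h$ has no eigenvalues, then for all $\beta\in(0,\infty]$ and $\mu\in\R$ there is exactly one equilibrium state,
\[
\omega_{\beta,\mu}=\omega_{F_{\beta,\mu}(h)}\circ\sigma_+=\omega_{F_{\beta,\mu}(h)}\circ\sigma_- .
\]
\item[(ii)] If $\omega$ is a state and $\omega\circ\alpha^0_t\to\omega'$ pointwise as $t\to\infty$, then $\omega\circ\alpha_t\to\omega'\circ\sigma_+$ pointwise. The limit is invariant under $\alpha_t$.
\end{itemize}
\end{proposition}

\begin{proof}
Letting $s\to\pm\infty$ in $\alpha^0_{-s}\alpha_s\alpha_t=\alpha^0_t\,\alpha^0_{-s-t}\alpha_{s+t}$ gives
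\begin{equation}\label{inter}
\sigma_\pm\alpha_t=\alpha^0_t\sigma_\pm .
\end{equation}
If $W$ is gauge invariant, $\sigma_\pm$ commute with $\varphi_s$, so they conjugate $\alpha_t\varphi_{-\mu t}$ to $\alpha^0_t\varphi_{-\mu t}$. Conjugate groups have corresponding KMS states and ground states, which proves (i). Claim (ii) follows from $\|\alpha_t(a)-\alpha_t^0\sigma_+(a)\|\to0$ and \eqref{inter}.
\end{proof}

It is essential for (i) that $\sigma_\pm$ be {\it surjective}; this is the property of asymptotic completeness. By uniqueness, no symmetry of the dynamics is broken at any temperature. By \eqref{inter}, the generator of the time evolution in the GNS representation of $\omega_{\beta,\mu}$ is unitarily equivalent to that of the free gas.

\section{Surfaces and junctions of lattice metals}

Let $\fg=\ell^2(\mathcal Y)$, where $\mathcal Y$ is the countable set of orbitals of one layer. A vector in $\fh=\fg\otimes\ell^2(\{1,2,\dots\})$ is a sequence $(\psi_z)_{z\ge1}$ in $\fg$, and $z$ is the depth. We take $h=\epsilon+d$, where $\epsilon$ acts in the same way in every layer and
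\begin{equation}\label{model}
\begin{split}
(d\psi)_1&=v\psi_1-\eta\psi_2,\qquad (d\psi)_2=-\eta\psi_1-\psi_3,\\
(d\psi)_z&=-\psi_{z-1}-\psi_{z+1}\quad(z\ge3).
\end{split}
\end{equation}
Here $\epsilon$ and $v$ are commuting bounded selfadjoint operators on $\fg$, and
\begin{equation}\label{nostates}
0<\eta\le1,\qquad \|v\|<2-\eta^2 .
\end{equation}
Condition \eqref{nostates} excludes surface bands. Let $\chi_L$ be the projection onto the first $L$ layers. The interacting subspace is $\fs=\chi_L\fh$, for some fixed $L$. We have two geometries in mind.

\medskip
{\bf (G1) A layer on a substrate.} Here $\mathcal Y=\Z^2\times\{\uparrow,\downarrow\}$, and $\epsilon$ is the planar hopping. The top layer has its own Hamiltonian $\epsilon+v$. The example of Section 1.2 has $v=0$.

\medskip
{\bf (G2) A planar junction.} Here $\fg=\fg_I\oplus\fg_{II}$ consists of two copies of the layer space, one for each metal, with the same $\epsilon$ on both, and $\eta=1$. The operator $v$ is $-\tau$ times the exchange of the two copies, where $\tau\in[0,1)$ is the tunnelling amplitude. The two half-spaces touch along their top layers.

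\begin{lemma}\label{lem:decay}
For every $L$ and every polynomial $R$,
\[
\|\chi_LR(d)e^{ith}\chi_L\|\le C(1+|t|)^{-3/2},
\]
where $C$ depends only on $L$, $R$, $\eta$ and $\|v\|$.
\end{lemma}

\begin{proof}
The unitary $e^{it\epsilon}$ commutes with $d$ and $\chi_L$, so we may set $\epsilon=0$. By the spectral theorem for $v$, it suffices to treat the case where $\fg=\mathbb C$ and $v$ is a real number, uniformly for $|v|\le v_0<2-\eta^2$. Then $d$ is a Jacobi matrix. For $E=-\zeta-\zeta^{-1}$ with $|\zeta|<1$ and ${\rm Im}\,\zeta>0$, the Schur complement formula gives
\begin{equation}\label{green}
\langle\delta_1,(d-E)^{-1}\delta_1\rangle=\frac1{v-E-\eta^2\zeta}=\frac\zeta{Q(\zeta)},
\qquad Q(\zeta)=1+v\zeta+c\zeta^2,
\end{equation}
with $c=1-\eta^2\in[0,1)$.

The polynomial $Q$ has no zeros in the closed unit disc. Indeed, non-real zeros satisfy $|\zeta|^2=1/c>1$, and for real $\zeta$ with $0<|\zeta|\le1$ we have $Q(\zeta)>(1-|\zeta|)(1-c|\zeta|)\ge0$. By compactness, $|Q|$ is bounded below on the disc, uniformly in $v$. The spectral measure of $\delta_1$ is therefore
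\[
\frac{\eta^2}{2\pi}\,\frac{\sqrt{4-E^2}}{|Q(e^{i\phi})|^2}\,dE,\qquad E=-2\cos\phi\in[-2,2],
\]
and the denominator is a polynomial in $E$.

Every $\delta_z$ is a polynomial in $d$ applied to $\delta_1$. Hence each matrix element of $\chi_LR(d)e^{itd}\chi_L$ has the form $\int_{-2}^2e^{itE}\sqrt{4-E^2}\,\rho(E)\,dE$, with $\rho$ bounded in $C^2$ uniformly in $v$. Let $|t|\ge1$. One integration by parts yields a factor $1/t$ and an amplitude that is $O((4-E^2)^{-1/2})$, with derivative $O((4-E^2)^{-3/2})$. The two end intervals of length $1/|t|$ contribute $O(|t|^{-1/2})$ to the new integral. So does the remaining interval, after a second integration by parts.
\end{proof}

With $h_\fs=\epsilon$ we have $\tilde J=(1+id)J$. The lemma, with $R(d)=1+d^2$, shows that (A2) holds for every $\theta<1/2$. Since vectors of finite depth are dense, it also gives
\begin{equation}\label{escape}
\lim_{t\to\infty}\|\chi_{L'}e^{ith}f\|=0\qquad\text{for all }f\in\fh\text{ and all }L'.
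\end{equation}
In particular, $h$ has no eigenvalues.

We now specify the initial states. Let $1_r$ be the projections onto the reservoirs; there is one reservoir in (G1), and there are two in (G2). In general, the $1_r$ are finitely many orthogonal projections on $\fg$ that sum to the identity and commute with $\epsilon$. For $L'\ge1$, let $h'=(1-\chi_{L'})h(1-\chi_{L'})$ be the Hamiltonian of the layers $z>L'$. It commutes with each $1_r$. We say that a state $\omega$ on $\cF$ has {\it thermal reservoirs} with parameters $(\beta^r,\mu^r)$ if, for some $L'$, it agrees on the CAR algebra of the layers $z>L'$ with $\omega_\varrho$, where
\[
\varrho=\sum_rF_r(h')1_r,\qquad F_r=F_{\beta^r,\mu^r}.
\]
Nothing is assumed about the first $L'$ layers.

\begin{theorem}\label{thm:main}
Let $h$ be given by \eqref{model} and \eqref{nostates}. There is a constant $w_0>0$, depending only on $p$, $L$, $\eta$ and $\|v\|$, with the following property. Let $W$ be a gauge invariant interaction in the first $L$ layers that satisfies (A1) with $\|w\|<w_0$. Then:
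\begin{itemize}
\item[(i)] Property (A3) holds.
\item[(ii)] For all $\beta\in(0,\infty]$ and $\mu\in\R$ there is exactly one equilibrium state $\omega_{\beta,\mu}$. If $W$ is replaced by $\lambda W$, the expectation of any polynomial in the fields of the first $L$ layers is a power series in $\lambda$. It converges for $|\lambda|\,\|w\|<w_0$, uniformly in $\beta$ and $\mu$.
\item[(iii)] The strong limits $P_r=\lim_{t\to\infty}e^{-ith}1_re^{ith}$ exist. If $\omega$ has thermal reservoirs with $\beta^r\in(0,\infty]$, then for all $a\in\cF$
\[
\lim_{t\to\infty}\omega(\alpha_t(a))=\omega_{\varrho_+}(\sigma_+(a))=:\omega_+(a),\qquad \varrho_+=\sum_rF_r(h)P_r .
\]
If all reservoirs have the same parameters $(\beta,\mu)$, in particular if there is only one, then $\omega_+=\omega_{\beta,\mu}$.
\end{itemize}
\end{theorem}

\begin{proof}
We take $w_0$ from \eqref{w0}, with $\theta=0$. Claims (i) and (ii) follow from Lemma \ref{lem:decay}, Corollary \ref{cor:moller} below, and Proposition \ref{prop:states}(i).

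The commutator $[h,1_r]$ lives in the top layer. By Lemma \ref{lem:decay}, the derivative of $e^{-ith}1_re^{ith}f$ is integrable when $f$ has finite depth. Thus $P_r$ exists, and it commutes with $h$.

Next, $h'-h=(h'-h)\chi_{L'+1}$. By \eqref{escape},
\[
(h'^n-h^n)e^{ith}f=\sum_{j=0}^{n-1}h'^j(h'-h)e^{ith}h^{n-1-j}f\longrightarrow0 .
\]
By polynomial approximation, $e^{-ith}F(h')e^{ith}\to F(h)$ strongly for every continuous $F$. The step function $F_{\infty,\mu}$ can be enclosed between continuous functions that differ only near $\mu$. Since $\mu$ is not an eigenvalue of $h$, the convergence holds weakly for $F=F_{\infty,\mu}$. It follows that $e^{-ith}\varrho e^{ith}\to\varrho_+$ weakly, and hence $\omega_\varrho\circ\alpha^0_t\to\omega_{\varrho_+}$.

Finally, let $a$ be a polynomial in the fields. By \eqref{escape}, the distance from $\alpha_t^0(a)$ to the algebra of the layers $z>L'$ tends to zero. So $\omega(\alpha^0_t(a))-\omega_\varrho(\alpha^0_t(a))\to0$, and by density $\omega\circ\alpha^0_t\to\omega_{\varrho_+}$ on $\cF$. Proposition \ref{prop:states}(ii) now gives (iii), since $\sum_rP_r=1$.
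\end{proof}

The threshold does not depend on $\epsilon$ or on $\mathcal Y$. It is the same for every dimension of the layer and for every perpendicular magnetic field. It also applies to junctions of any finite area.

\medskip
{\bf Remark 1.} Some smallness condition is necessary. Take the Hubbard layer of Section 1.2, and the state in which all spin-down orbitals are filled and all spin-up orbitals are empty. In its GNS representation, a single added spin-up electron evolves with the operator $h_U$ obtained by setting $v=U$ in \eqref{model}. If $\sigma_+$ exists, then $e^{-ith}e^{ith_U}f$ converges for every $f$, and \eqref{escape} forces $\chi_1e^{ith_U}f\to0$. But for $|U|>2-\eta^2$ the polynomial $Q$ in \eqref{green} has a zero in $(-1,1)$. Then $h_U$ has a surface band, on which $\|\chi_1e^{ith_U}f\|$ is constant and non-zero. So (A3) fails.

\medskip
{\bf Remark 2.} Assumption (A2) also holds in the continuum. Let $h$ be minus the Dirichlet Laplacian on $\R^2\times(0,\infty)$. Let $\fs$ be spanned by the orbitals $\phi(\cdot-x)\otimes\psi$, $x\in\Z^2$, with $\phi\in C_c^\infty((0,1)^2)$ and $\psi\in C^\infty_c((0,\infty))$, and take $h_\fs=0$. Then $\tilde J^*e^{ith}\tilde J$ is a finite sum of uniformly bounded planar operators, multiplied by numbers $\langle\psi_1,e^{-it\partial_z^2}\psi_2\rangle$ with $\psi_1,\psi_2\in C_c^\infty((0,\infty))$. These numbers are $O(|t|^{-3/2})$, by the method of images.

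\section{Existence of M\o ller automorphisms}

Throughout this section we assume (A1) and (A2). Put $W_\Lambda(t)=\alpha^0_{-t}(W_\Lambda)$ and
\[
D^\Lambda(t_1,\dots,t_n)\,a=[W_\Lambda(t_n),\dots,[W_\Lambda(t_1),a]\dots].
\]
For $t>0$, the maps $\sigma^\Lambda_t=\alpha^0_{-t}\alpha^\Lambda_t$ and their inverses have the Dyson series
\begin{align}
\sigma_t^\Lambda(a)&=a+\sum_{n\ge1}i^n\int_{0<t_1<\dots<t_n<t}D^\Lambda(t_1,\dots,t_n)\,a\;dt_1\cdots dt_n,\label{dyson}\\
(\sigma_t^\Lambda)^{-1}(a)&=a+\sum_{n\ge1}(-i)^n\int_{0<t_n<\dots<t_1<t}D^\Lambda(t_1,\dots,t_n)\,a\;dt_1\cdots dt_n .\label{dysoninv}
\end{align}
For $t<0$ there are analogous series over simplices in $[t,0]^n$. We write $\gamma_t(f)=\gamma(e^{-ith}f)$.

\begin{theorem}\label{thm:tree}
Let $f\in\fs$, $t_0\in\R$ and $n\ge1$. There is a symmetric function $G_n$ on $\R^n$ such that, for all finite $\Lambda$,
\[
\|D^\Lambda(t_1,\dots,t_n)\,\gamma_{t_0}(f)\|\le G_n(t_1,\dots,t_n),
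\]
and
\[
\frac1{n!}\int_{\R^n}\Big(1+\max_j|t_j-t_0|\Big)^\theta G_n\;dt_1\cdots dt_n\le M\|f\|\,\Big(\frac{\|w\|}{w_0}\Big)^n .
\]
\end{theorem}

We first draw the consequence that was used in Section 3. Let $\cF_0$ be the unital algebra generated by the $\gamma_t(f)$ with $t\in\R$ and $f\in\fs$, together with the $\gamma(f)$ for which $f$ is orthogonal to all the spaces $e^{ith}\fs$. It is dense in $\cF$.

\begin{corollary}\label{cor:moller}
If $\|w\|<w_0$, then (A3) holds. The convergence $\alpha_t^\Lambda(a)\to\alpha_t(a)$ is uniform in $t\in\R$. For $a\in\cF_0$,
\[
\|\alpha^0_{-t}\alpha_t(a)-\sigma_\pm(a)\|\le C_a(1+|t|)^{-\theta}\qquad(\pm t\ge0).
\]
If $W$ is replaced by $\lambda W$ and $a\in\cF_0$, then $\sigma_\pm(a)$ is a power series in $\lambda$ that converges in norm for $|\lambda|\,\|w\|<w_0$.
\end{corollary}

\begin{proof}
We begin by removing $\Lambda$ at fixed order. Let $\cF_{\le n}$ be the closure of the polynomials of degree at most $n$ in the fields. By Lemma \ref{lem:bernstein} below, with $\fN=\fM=\fh$ and $u_l=J$, the maps $[W_\Lambda,\cdot\,]:\cF_{\le n}\to\cF_{\le n+p}$ are bounded uniformly in $\Lambda$. By \eqref{norm}, they converge as $\Lambda\nearrow\cX$ on polynomials in the $\gamma(e_x)$ and the $\gamma(f)$ with $f\perp\fs$. Such polynomials are dense in $\cF_{\le n}$, so the maps converge strongly. The same holds for $[W_\Lambda(t),\cdot\,]$, because $\alpha_t^0$ preserves $\cF_{\le n}$. Composing these maps, we see that $D^\Lambda(t_1,\dots,t_n)a$ converges in norm for every polynomial $a$.

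Now let $a$ be one of the generators of $\cF_0$. A generator of the second kind commutes with every $W_\Lambda(t)$ and is fixed by $\sigma^\Lambda_t$. For $a=\gamma_{t_0}(f)$, Theorem \ref{thm:tree} gives a summable majorant for \eqref{dyson} and \eqref{dysoninv} that is independent of $\Lambda$ and $t$. By dominated convergence, $\sigma^\Lambda_t(a)$ and $(\sigma_t^\Lambda)^{-1}(a)$ converge uniformly in $t$ to limits $\sigma_t(a)$ and $\sigma'_t(a)$. These converge in turn, as $t\to\pm\infty$, to limits $\sigma_\pm(a)$ and $\sigma'_\pm(a)$. The error in the last limit comes from the region $\max_j|t_j|>|t|$, so it is $O((1+|t|)^{-\theta})$. The limits are power series in the coupling. All these statements pass to $\cF_0$ by taking sums and products.

All maps involved are isometric $*$-homomorphisms, so the convergence statements extend from $\cF_0$ to $\cF$. If automorphisms $\sigma_j$ converge pointwise to $\sigma$, and their inverses converge pointwise to $\sigma'$, then
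\[
\|\sigma\sigma'(a)-a\|=\lim_j\|\sigma_j(\sigma'(a)-\sigma_j^{-1}(a))\|=0,
\]
so $\sigma$ is surjective. Applying this twice shows that $\sigma_t$ and $\sigma_\pm$ are automorphisms. Finally, $\alpha_t=\alpha^0_t\sigma_t$ is the limit of $\alpha^\Lambda_t$, uniformly in $t$, and is therefore a strongly continuous group.
\end{proof}

Since the convergence is uniform in time, the limits of infinite area and of infinite time commute. For the models of Section 3, the rate holds with any $\theta<1/2$, with $w_0$ depending on $\theta$.

\medskip
The proof of Theorem \ref{thm:tree} needs two lemmas and some facts about Clifford algebras; see [PR] for background. From now on Hilbert spaces are regarded as real ones, with the scalar product in \eqref{car}, and maps between them need only be real-linear. For such a space $\fM$, let $\cC(\fM)$ be the $C^*$-algebra generated by selfadjoint operators $\gamma(f)$, $f\in\fM$, subject to \eqref{car}. Thus $\cF=\cC(\fh)$. We write $\gamma(f_1)\wedge\dots\wedge\gamma(f_q)$ for the antisymmetrized product, normalized so that it equals the ordinary product when the factors anticommute.

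An isometry of Hilbert spaces induces a $*$-homomorphism of the algebras. For a closed subspace $\fM'\subset\fM$, the trace-preserving conditional expectation $\mathsf E:\cC(\fM)\to\cC(\fM')$ has norm one and commutes with left and right multiplication by elements of $\cC(\fM')$. In a wedge product, it replaces each $f_l$ by its projection onto $\fM'$, as one checks in an orthonormal basis adapted to $\fM'$. A contraction $T$ is the isometry $f\mapsto Tf\oplus(1-T^*T)^{1/2}f$ followed by a projection. It therefore induces a linear map $\Gamma(T)$ of norm one with
\begin{equation}\label{Gamma}
\Gamma(T)\big(\gamma(f_1)\wedge\dots\wedge\gamma(f_q)\big)=\gamma(Tf_1)\wedge\dots\wedge\gamma(Tf_q).
\end{equation}

Let $\fN\subset\fM$ be a closed subspace. We say that $a\in\cC(\fM)$ has {\it degree at most $n$ in $\fN$} if it is a finite linear combination of products $\gamma(f_1)\cdots\gamma(f_m)$ in which every $f_l$ lies in $\fN$ or in $\fN^\perp$, and at most $n$ of them lie in $\fN$.

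The first lemma is our version of the estimate in [Ku]. The strategy of splitting the Hamiltonian into sums of commuting terms is taken from there.

\begin{lemma}\label{lem:bernstein}
Let $q$ be even, let $u_1,\dots,u_q:\fs\to\fN$ be bounded, let $\Lambda$ be finite, and put
\[
V=i^{q/2}\sum_{X=\{x_1<\dots<x_q\}\subset\Lambda}w_X\;\gamma(u_1e_{x_1})\wedge\dots\wedge\gamma(u_qe_{x_q}).
\]
If $a$ has degree at most $n$ in $\fN$, then
\[
\|[V,a]\|\le2q^{1+q/2}\,\|w\|\,\|u_1\|\cdots\|u_q\|\;n\,\|a\| .
\]
\end{lemma}

\begin{proof}
We may assume that $\|u_l\|=1$ for all $l$, and that $w_X=0$ unless $X\subset\Lambda$ and $|X|=q$.

Suppose first that the sets $X$ with $w_X\ne0$ are pairwise disjoint and that $|w_X|\le1$. Let $Y$ be their union. Define $u:\ell^2(Y;\R)\to\fN$ by $ue_x=q^{-1/2}u_le_x$ if $x$ is the $l$-th element of its set. By the Cauchy--Schwarz inequality, $u$ is a contraction. The vectors
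\[
\tilde e_x=ue_x\oplus(1-u^*u)^{1/2}e_x\in\fM\oplus\ell^2(Y;\R)
\]
are therefore orthonormal, and they are orthogonal to $\fM\ominus\fN$. Put
\[
\tilde\gamma_X=i^{q/2}\gamma(\tilde e_{x_1})\cdots\gamma(\tilde e_{x_q}),\qquad \tilde V=\sum_Xw_X\tilde\gamma_X .
\]
The $\tilde\gamma_X$ are commuting selfadjoint unitaries. If $\mathsf E$ is the conditional expectation onto $\cC(\fM)$, then $V=q^{q/2}\mathsf E\tilde V$, and hence $[V,a]=q^{q/2}\mathsf E[\tilde V,a]$.

Decompose every vector of $\fN$ that occurs in $a$ along the $\tilde e_x$ and their orthogonal complement. This writes $a$ as a finite linear combination of products $c$, each with at most $n$ factors $\gamma(\tilde e_x)$ and with all other factors coming from that complement. Each $\tilde\gamma_X$ commutes or anticommutes with $c$. At most $n$ of them anticommute with $c$, because the sets $X$ are disjoint. Consequently
\[
e^{is\tilde V}c\,e^{-is\tilde V}=\Big(\prod_{X:\ \tilde\gamma_Xc=-c\tilde\gamma_X}e^{2isw_X\tilde\gamma_X}\Big)c
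\]
is a finite sum of exponentials in $s$, with frequencies in $[-2n,2n]$. The same is then true of $A(s)=e^{is\tilde V}ae^{-is\tilde V}$, and $\|A(s)\|=\|a\|$ for real $s$.

Bernstein's inequality ([Bo], Theorem 11.1.2) states that an entire function of exponential type $\tau$, bounded in modulus by $B$ on $\R$, has derivative bounded by $\tau B$ on $\R$. We apply it to $\ell(A(s))$ for all linear functionals $\ell$ of norm one, and obtain $\|[\tilde V,a]\|=\|A'(0)\|\le2n\|a\|$. Thus
\begin{equation}\label{disjoint}
\|[V,a]\|\le2q^{q/2}\,n\,\|a\| .
\end{equation}

In the general case, give each $X$ with $w_X\neq0$ an independent exponential clock of rate $|w_X|$. Select $X$ if its clock rings before those of all other sets that meet $X$. The selected sets are disjoint, and $X$ is selected with probability
\[
\pi_X=\frac{|w_X|}{\sum_{X'\cap X\ne\emptyset}|w_{X'}|}\ge\frac{|w_X|}{q\|w\|}.
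\]
Therefore $V/(q\|w\|)$ is the expectation of the operator with coefficients $w_X/(q\|w\|\pi_X)$ on the selected sets and $0$ on the others. These coefficients have modulus at most one, so \eqref{disjoint} applies.
\end{proof}

The second lemma constructs the time slots. One would like to decompose $\fh$ itself according to the time at which a particle visits $\fs$. This would involve the square root of a convolution operator, and its kernel need not be integrable. We avoid the square root by using fields that are not selfadjoint, as one does in Gram representations of fermionic covariances.

\begin{lemma}\label{lem:slots}
There are a Hilbert space $\fM=\bigoplus_{b\in\Z}\fM_b$, bounded maps $u^\pm_{t,b}:\fs\to\fM_b$ for $t\in\R$, and a continuous function $m\geq0$ with the following properties.
\begin{itemize}
\item[(i)] We have $\|u^+_{t,b}\|+\|u^-_{t,b}\|\le m(b-t)$. The function $\bar m(s)=(1+|s|)^\theta m(s)$ satisfies
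\begin{equation}\label{Mbounds}
\sup_t\sum_{b\in\Z}\bar m(b-t)\le M,\qquad\int_\R\bar m(s)\,ds\le M .
\end{equation}
\item[(ii)] For $f\in\fs$, define elements of $\cC(\fM)$ by
\begin{equation}\label{hat}
\hat\gamma_t(f)=\sum_{b\in\Z}\big(\gamma(u^+_{t,b}f)+i\gamma(u^-_{t,b}f)\big).
\end{equation}
They have the same anticommutators as the $\gamma_t(f)$. For every non-commutative polynomial $R$,
\[
\|R(\gamma_{t_1}(f_1),\dots,\gamma_{t_n}(f_n))\|\le\|R(\hat\gamma_{t_1}(f_1),\dots,\hat\gamma_{t_n}(f_n))\| .
\]
\end{itemize}
\end{lemma}

\begin{proof}
Let $\fL=L^2(\R;\fs)$. For integrable $\phi\in\fL$, put $\cJ\phi=\int e^{-ish}\tilde J\phi(s)\,ds$. By \eqref{kappa} and Young's inequality, $\|\cJ\phi\|^2\le\kappa\|\phi\|^2$, so $\cJ$ extends to a bounded map $\fL\to\fh$. The positive operator $\cK=\cJ^*\cJ$ is given by
\[
(\cK\phi)(s)=\int\tilde J^*e^{i(s-s')h}\tilde J\,\phi(s')\,ds' .
\]
The derivative of $e^{-s}e^{-ish}Je^{ish_\fs}f$ is $-e^{-s}e^{-ish}\tilde Je^{ish_\fs}f$. Integrating over $s>0$ and applying $e^{-ith}$, we find
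\begin{equation}\label{factor}
e^{-ith}f=\cJ\Phi_tf,\qquad(\Phi_tf)(s)=1_{s>t}\,e^{-(s-t)}e^{i(s-t)h_\fs}f\qquad(f\in\fs).
\end{equation}

Let $\fM=\fL\oplus\fL$. Let $\fM_b$ consist of the pairs of functions supported in $[b,b+1)$, and let $\Pi_b$ be the projection onto $\fM_b$. Define
\[
U^+\phi=(1+\tfrac14\cK)\phi\oplus0,\qquad U^-\phi=0\oplus(1-\tfrac14\cK)\phi,\qquad u^\pm_{t,b}=\Pi_bU^\pm\Phi_t .
\]

(i) Put $r_0(s)=1_{s>0}e^{-s}$ and $r=r_0+\frac14k*r_0$. Then $\|(U^\pm\Phi_tf)(s)\|\le r(s-t)\|f\|$. The function $e^sr(s)$ is non-decreasing, so $r(s')\le e^2r(s)$ whenever $s'\le s\le s'+2$. The first bound in (i) therefore holds with
\[
m(s)=2e^2\int_{s+1}^{s+2}r(s')\,ds' .
\]
In this integral, $1+|s|\le3(1+|s'|)$. Both quantities in \eqref{Mbounds} are thus at most
\[
6e^2\int(1+|s|)^\theta r(s)\,ds\le12e^2(1+\kappa/4)\le M .
\]

(ii) Put $\hat\gamma(\phi)=\gamma(U^+\phi)+i\gamma(U^-\phi)$, so that $\hat\gamma_t(f)=\hat\gamma(\Phi_tf)$. Then
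\[
\{\hat\gamma(\phi),\hat\gamma(\phi')\}=2\phi\cdot\big[(1+\tfrac14\cK)^2-(1-\tfrac14\cK)^2\big]\phi'=2\,\cJ\phi\cdot\cJ\phi' .
\]
Together with \eqref{factor}, this proves the claim about anticommutators.

The map $T(\phi\oplus\phi')=\cJ(1+\frac14\cK)^{-1}\phi$ is a contraction from $\fM$ to $\fh$, since $x\le(1+x/4)^2$ for $x\ge0$. It satisfies $TU^+=\cJ$ and $TU^-=0$. By \eqref{Gamma}, $\Gamma(T)$ sends a wedge product of the $\hat\gamma(\phi_l)$ to the wedge product of the $\gamma(\cJ\phi_l)$. By Wick's theorem, an ordinary product of fields is a linear combination of wedge products whose coefficients depend only on the anticommutators. These agree for the two families. Hence
\[
\Gamma(T)\big(\hat\gamma(\phi_1)\cdots\hat\gamma(\phi_n)\big)=\gamma(\cJ\phi_1)\cdots\gamma(\cJ\phi_n).
\]
Since $\Gamma(T)$ has norm one, (ii) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tree}]
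By Lemma \ref{lem:slots}(ii), it suffices to bound the multiple commutator in which every field $\gamma_t$ is replaced by $\hat\gamma_t$. Let $\hat W_\Lambda(t)$ be the operator obtained in this way from $W_\Lambda(t)$. At fixed $t$, the $\hat\gamma_t(e_x)$ with different $x$ anticommute, so the products in $\hat W_\Lambda(t)$ are wedge products. Inserting \eqref{hat} and expanding, we get the absolutely convergent sum
\[
\hat W_\Lambda(t)=\sum_{\bb}W_{\bb}(t).
\]
Here $\bb=(b_1,\dots,b_q)$ runs over integer sequences of even length $q$, with $2\le q\le p$. The operator $W_{\bb}(t)$ collects the terms with $|X|=q$ whose $l$-th factor lies in the slot $b_l$ for every $l$.

Each $W_{\bb}(t)$ is a sum, over the $2^q$ choices of signs, of powers of $i$ times operators of the form treated in Lemma \ref{lem:bernstein}. The maps are $u_l=u^\pm_{t,b_l}$, and the subspace is $\fM_{\bb}=\fM_{b_1}+\dots+\fM_{b_q}$. If $a$ has degree at most $N$ in $\fM_{\bb}$, it follows that
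\begin{equation}\label{step}
\|[W_{\bb}(t),a]\|\le g\,m_{\bb}(t)\,N\,\|a\|,
\end{equation}
where
\[
g=2p^{1+p/2}\|w\|,\qquad m_{\bb}(t)=\prod_lm(b_l-t).
\]
In the same way, $\hat\gamma_{t_0}(f)=\sum_{\bb_0}a_{\bb_0}$, where $\bb_0$ runs over sequences of length one. The term $a_{\bb_0}$ is linear in the fields of the slot $\bb_0$, and $\|a_{\bb_0}\|\le m_{\bb_0}(t_0)\|f\|$.

Fix $\bb_0,\dots,\bb_n$, and let $\nu(\bb,\bb')$ be the number of pairs $(l,l')$ with $b_l=b'_{l'}$. The operator
\[
[W_{\bb_{j-1}}(t_{j-1}),\dots,[W_{\bb_1}(t_1),a_{\bb_0}]\dots]
\]
is a finite linear combination of products with one field for each entry of $\bb_0,\dots,\bb_{j-1}$, and that field belongs to the corresponding slot. Different slots are orthogonal. So the degree of this operator in $\fM_{\bb_j}$ is at most $\sum_{i<j}\nu(\bb_i,\bb_j)$. Applying \eqref{step} $n$ times, we obtain
\[
\|D^\Lambda(t_1,\dots,t_n)\gamma_{t_0}(f)\|\le\|f\|\,g^n\sum_{\bb_0,\dots,\bb_n}\ \prod_{j=0}^nm_{\bb_j}(t_j)\ \prod_{j=1}^n\sum_{i=0}^{j-1}\nu(\bb_i,\bb_j).
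\]

From here on we argue as in [FMU]. Expanding the last product assigns to each $j\ge1$ a parent $i<j$, and so defines a tree on $\{0,\dots,n\}$. We enlarge the sum to all trees $\mathcal T$ on this set, and define
\[
G_n=\|f\|\,g^n\sum_{\mathcal T}\ \sum_{\bb_0,\dots,\bb_n}\ \prod_{j=0}^nm_{\bb_j}(t_j)\prod_{\{i,j\}\in\mathcal T}\nu(\bb_i,\bb_j).
\]
This function is symmetric in $t_1,\dots,t_n$ and does not depend on $\Lambda$.

In a non-zero term, every vertex $j$ is joined to $0$ by a chain in which consecutive vertices share a slot. In a shortest such chain no slot is used twice. The triangle inequality along this chain gives
\[
1+|t_j-t_0|\le\prod_{i=0}^n\prod_{l}\big(1+|(\bb_i)_l-t_i|\big).
\]
The weight in the theorem is therefore absorbed when we replace each $m_{\bb}$ by $\bar m_{\bb}$, the corresponding product of factors $\bar m$.

We now sum and integrate over the vertices of $\mathcal T$, starting from the leaves. For any $\bb'$ of length at most $p$,
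\begin{equation}\label{leaf}
\int_\R dt\sum_{\bb}\bar m_{\bb}(t)\,\nu(\bb',\bb)\le\tfrac12p^3M^p .
\end{equation}
To see this, note that there are $p/2$ choices for the length $q$ of $\bb$, and at most $p^2$ choices for the pair of coinciding entries. Once these are made, one entry of $\bb$ is fixed. By \eqref{Mbounds}, the sum over the other entries at fixed $t$ is at most $M^{q-1}$, and the integral of the remaining factor is at most $M$.

After $n$ uses of \eqref{leaf}, only the sum over $\bb_0$ is left, and it is at most $M$. By Cayley's formula there are $(n+1)^{n-1}\le e^nn!$ trees. The weighted integral in the theorem is thus bounded by
\[
M\|f\|\,\big(\tfrac12e\,g\,p^3M^p\big)^n=M\|f\|\,(\|w\|/w_0)^n. \qedhere
\]
\end{proof}

The size of the interacting region enters nowhere in this argument. The sum over the surface is taken inside the operator $V$ of Lemma \ref{lem:bernstein}, before any norm is estimated.

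\section{Explicit calculation of the heat flux through a plane}

We take the geometry (G2) without tunnelling, $\tau=0$, and with spinless fermions. The planar dispersion is $\epsilon(k)=-2\cos k_1-2\cos k_2$. The two metals are coupled by
\[
W=\lambda\sum_{x\in\Z^2}n^I_xn^{II}_x,
\]
where $n_x^r$ is the occupation number of the site $x$ in the top layer of metal $r$. They exchange energy but no particles. We apply Theorem \ref{thm:main} with $L=2$, $|\lambda|<2w_0$ and $0<\beta^I,\beta^{II}<\infty$. Since $P_r=1_r$, the stationary state is $\omega_+=\omega^0\circ\sigma_+$, where $\omega^0$ is the product of the two free equilibrium states.

Let a dot denote the derivative with respect to the free dynamics. The energy gained per unit time by metal $I$ is the formal sum of the translates of $Q^I$, and similarly for metal $II$, where
\[
Q^I=-\lambda\,\dot n^I_0\,n_0^{II},\qquad Q^{II}=-\lambda\,n^I_0\,\dot n_0^{II}.
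\]
The terms of $W$ commute with each other, so $Q^I+Q^{II}$ is the derivative of $-\lambda\alpha_t(n_0^In_0^{II})$ at $t=0$. Its expectation in $\omega_+$ vanishes. The heat flux and the entropy production, both per unit area, are therefore
\[
\mathcal P=\omega_+(Q^I)=-\omega_+(Q^{II}),\qquad\mathcal E=(\beta^I-\beta^{II})\,\mathcal P .
\]

Let $\rho(E)=\frac1{2\pi}\sqrt{(4-E^2)_+}$. The structure factor of the surface of metal $r$ is
\begin{multline}\label{S}
S_r(q,E)=\int_{[-\pi,\pi]^2}\frac{dk}{(2\pi)^2}\int_\R dE'\,\rho(E'-\epsilon(k))\,\rho(E'+E-\epsilon(k+q))\\
\times F_r(E')\big(1-F_r(E'+E)\big).
\end{multline}

\begin{theorem}\label{thm:flux}
The flux $\mathcal P$ is analytic in $\lambda$ for $|\lambda|<2w_0$, and
\[
\mathcal P=2\pi\lambda^2\int_{[-\pi,\pi]^2}\frac{dq}{(2\pi)^2}\int_0^\infty dE\;E\,S_I(q,E)S_{II}(q,E)\big(e^{-\beta^{II}E}-e^{-\beta^IE}\big)+O(\lambda^3).
\]
If $\beta^I\ne\beta^{II}$, then $\mathcal E>0$ for all sufficiently small $\lambda\ne0$.
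\end{theorem}

Heat thus flows from the hotter metal to the colder one, at a non-zero rate per unit area. The coefficient is the one predicted by the golden rule.

\begin{proof}
The operator $Q^I$ is a polynomial in the fields of the first two layers. Analyticity follows from Corollary \ref{cor:moller}. Since $\omega^0(Q^I)=0$, the series \eqref{dyson} gives
\[
\mathcal P=i\int_0^\infty\omega^0([W(t),Q^I])\,dt+O(\lambda^3),
\]
where the commutator is the limit of those with $W_\Lambda(t)$.

Put $\bar n_r=\omega^0(n^r_0)$ and $C_r(x,t)=\omega^0(\alpha^0_t(n_x^r)\,n^r_0)-\bar n_r^2$. By Wick's theorem and the spectral measure found in the proof of Lemma \ref{lem:decay},
\[
C_r(x,t)=\int\frac{dq}{(2\pi)^2}\int dE\;e^{iq\cdot x-iEt}S_r(q,E).
\]
The function $S_r$ is continuous and has compact support in $E$. Hence $C_r$ and its time derivative $\dot C_r$ belong to $L^2(\Z^2\times\R)$. Both are also summable in $x$, locally uniformly in $t$, because they are sums of products of two square-summable kernels. As $\omega^0$ is a product state,
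\begin{equation}\label{second}
i\,\omega^0([W(t),Q^I])=-2\lambda^2\sum_x{\rm Im}\Big\{\dot C_I(x,-t)\big(\bar n_{II}^2+C_{II}(x,-t)\big)\Big\}.
\end{equation}

The term with $\bar n_{II}^2$ is a total derivative in $t$, and it integrates to zero. Indeed, $C_I(x,0)$ is real, and $\sum_xC_I(x,t)=\int e^{-iEt}S_I(0,E)\,dE$ tends to zero as $|t|\to\infty$.

For the other term, let $Z(t)=\sum_x\dot C_I(x,t)C_{II}(x,t)$. From $C_r(-x,-t)=\overline{C_r(x,t)}$ we get $Z(-t)=-\overline{Z(t)}$. By Plancherel's theorem, the integral of \eqref{second} over $t>0$ equals
\[
i\lambda^2\int_\R Z(t)\,dt=2\pi\lambda^2\int\frac{dq}{(2\pi)^2}\int_\R dE\;E\,S_I(q,E)\,S_{II}(-q,-E).
\]
A change of variables in \eqref{S} shows that $S_r(-q,-E)=e^{-\beta^rE}S_r(q,E)$. Substituting $(q,E)\to(-q,-E)$ in the region $E<0$ gives the stated formula.

Finally, $S_r\ge0$ everywhere, and $S_r>0$ near $(q,E)=(0,0)$. The coefficient of $\lambda^2$ is therefore non-zero when $\beta^I\neq\beta^{II}$, and it has the sign of $\beta^I-\beta^{II}$.
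\end{proof}

\end{document}
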